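# Computational Optimal Transport: Complexity by a Sampled Barrier Is Optimal up to a $\log\log n$ Factor

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the computation of an optimal transport (OT) plan between two discrete distributions of size $n$, with costs in $[0,1]$ and additive error $\varepsilon\ge n^{-O(1)}$. We give a Las Vegas algorithm with expected complexity
$$O\left(n^2+n^2\log(1/\varepsilon)\,\frac{\log\log n}{\log n}\right).$$
For $\varepsilon\ge n^{-1/\log\log n}$ this is $O(n^2)$, which is optimal. For polynomially bounded integer data, the algorithm finds an exact solution in $O(n^2\log\log n)$ operations. If the cost matrix also has a bounded number of distinct values, it needs only $O(n^2)$ operations. To our knowledge, $O(n^2)$ was previously available only for constant $\varepsilon$, and the best bound for small $\varepsilon$ was $n^2\log^{O(1)}n$.

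## 1. Introduction

OT distances are a standard tool for comparing histograms in machine learning, statistics and imaging. Given a cost matrix $C\in\mathbb R_+^{n\times n}$ and probability vectors $r,c\in\mathbb R^n$, the *OT problem* is
$$\mathrm{OT}(r,c):=\min_{X\in\mathcal U(r,c)}\langle C,X\rangle,\qquad \mathcal U(r,c):=\{X\in\mathbb R_+^{n\times n}:X\mathbf 1=r,\ X^T\mathbf 1=c\}.\tag{1}$$
We look for a plan $\widehat X\in\mathcal U(r,c)$ with
$$\langle C,\widehat X\rangle\le \mathrm{OT}(r,c)+\varepsilon.\tag{2}$$
Any algorithm for this task must read $\Omega(n^2)$ entries of $C$. We ask whether more work than that is needed.

We count operations of a word RAM, that is, arithmetic and bit operations on $O(\log n)$-bit integers and array accesses. The entries of $C$ are integers not exceeding $n^a$, and the entries of $r,c$ are multiples of $1/D$, where $D\le n^a$ is an integer and $a$ is any fixed constant. Real data with $\varepsilon\ge\|C\|_\infty n^{-O(1)}$ reduce to this case in $O(n^2)$ operations: one rounds the data and restores the marginals at the end by Algorithm 2 of (Altschuler et al., 2017).

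**Related work.** In this paragraph, $\|C\|_\infty=1$. Following the entropic approach of (Cuturi, 2013), Altschuler et al. (2017) proved the bound $\widetilde O(n^2/\varepsilon^3)$ for Sinkhorn's algorithm. Dvurechensky et al. (2018) improved it to $\widetilde O(n^2/\varepsilon^2)$ and stated the bound $\widetilde O(\min\{n^{9/4}/\varepsilon,n^2/\varepsilon^2\})$ for accelerated gradient descent. The latter treats the norm of a dual solution as a constant. Taking this norm into account, Lin et al. (2019) obtained $\widetilde O(n^{5/2}/\varepsilon)$.

Later results are listed in Table 1. The strongest ones known to us are those of (Lahn et al., 2019) for large $\varepsilon$ and (van den Brand et al., 2020) for small $\varepsilon$. Almost-linear-time flow algorithms do not improve them on a dense matrix.

*Table 1.* Complexity of finding a plan satisfying (2), for $\|C\|_\infty=1$ and $\varepsilon\ge n^{-O(1)}$.

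| Reference | Complexity |
|---|---|
| (Dvurechensky et al., 2018), as stated | $\widetilde O(\min\{n^{9/4}/\varepsilon,\ n^2/\varepsilon^2\})$ |
| (Blanchet et al., 2018; Quanrud, 2019; Jambulapati et al., 2019) | $\widetilde O(n^2/\varepsilon)$ |
| (Lahn et al., 2019) | $O(n^2/\varepsilon+n/\varepsilon^2)$ |
| (Chen et al., 2022; van den Brand et al., 2023; Haeupler et al., 2026) | $n^{2+o(1)}$ |
| (van den Brand et al., 2020) | $n^2\log^2(1/\varepsilon)\log^{O(1)}n$ |
| This paper, all $\varepsilon$ | $O(n^2\log\log n)$ |
| This paper, $\varepsilon\ge n^{-1/\log\log n}$ or $O(1)$ cost values | $O(n^2)$ |

**Our contributions** are the following.

- If $C$ has at most $d\ge2$ distinct entries, we find a plan satisfying (2) in an expected number of operations
$$O\left(n^2+n^2\,\frac{\log(\|C\|_\infty/\varepsilon)}{\log n}\,\log\min\{d,\log n\}\right).\tag{3}$$
- As a consequence, we solve (1), and in particular the assignment problem, exactly in $O(n^2\log\log n)$ operations. We find a maximum bipartite matching in $O(n^2)$ operations.
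- The main tool is a path-following method whose barrier contains only a random sample of the constraints. It reduces a bound on the duality gap by a constant factor with $O(1)$ operations per constraint.

We fall short of the bound $O(n^2)$ for general costs and $\varepsilon<n^{-1/\log\log n}$, where a factor of at most $\log\log n$ remains.

Several ingredients come from earlier work. We use two results as black boxes: the dynamic cut structure of (van den Brand et al., 2024) and the flow algorithm of (van den Brand et al., 2023). Descent on a barrier by shifting cuts is from the former paper, and Li (2026) uses the same structure to sparsify residual graphs. Lazy updates of slacks on a dyadic schedule come from robust interior point methods (van den Brand et al., 2020; Lee & Vempala, 2021). Our sampling argument is in the spirit of (Clarkson, 1995; Assadi, 2024). Compression by auxiliary vertices is due to Feder & Motwani (1995), and table lookup to Arlazarov et al. (1970). Indexing by pairs of vertices in a block, as in our Lemma 1, resembles (Fredman, 1976) and the dynamic 3-spanner of (Bhattacharya et al., 2022).

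**Notation.** We write $\log$ for $\log_2$, and $\widetilde O$ hides powers of $\log n$. A positive number is *moderate* if it lies between $n^{-O(1)}$ and $n^{O(1)}$. Constants depend only on $a$, and $n$ is assumed to exceed a sufficiently large constant. Rows and columns of $C$ are distinct vertices; $i$ always denotes a row and $j$ a column.

## 2. Sampled Barrier Method

This section develops a method for systems of difference constraints on a three-layer graph. Section 3 applies it to compressed versions of the problem dual to (1).

### 2.1. General Problem and Algorithm

Fix a partition of the columns into *groups* of size at most $\log n$. Let $E$ be the set of all pairs $e=(i,G)$ of a row and a group. Its size $m$ satisfies $n^2/\log n\le m\le n^2$.

The vertex set $V$ of a *hub graph* consists of the rows, the columns and, for each group, at most $n^{0.01}$ *hubs*. Each $e=(i,G)\in E$ is a *row edge* from $i$ to a hub $\sigma(e)$ of $G$. Each hub receives at least one row edge and has a *hub edge* to every column of its group. The graph is connected and has $O(n^{1.01})$ vertices and hub edges.

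For $y\in\mathbb R^V$, an edge $e$ from $v$ to $w$ has *slack* $s_e(y):=s_e(0)-y_v+y_w$, where the $s_e(0)$ are given moderate $O(\log n)$-bit numbers. We call $y$ *feasible* if all slacks are positive. We are also given the gradient of an objective $\ell(y)=\sum_e\xi_es_e(y)$, where the sum is over all edges and all $\xi_e$ are moderate.

Let $W\in[n^{0.5},2n^{0.5})$ and $T\in[n^{0.1},2n^{0.1})$ be powers of two, and let $\Lambda:=\lceil n^{0.55}\rceil$. The *sample* $Q\subseteq E$ contains each element independently with probability $1/W$. We redraw it unless $N:=|Q|$ lies in $[m/(2W),2m/W]$.

Given a fixed family $\mathcal F$ of $2^{\widetilde O(n^{1.01})}$ subsets of $E$, we call $Q$ *good* if
$$|U|\le 2W|U\cap Q|+Wn^{1.02}\qquad\text{for all }U\in\mathcal F.\tag{4}$$
By the Chernoff bound, each $U$ violates (4) with probability at most $\exp(-n^{1.02}/8)$. Hence $Q$ is good with probability $1-o(1)$.

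The hub graph may depend on $Q$, provided that it belongs to a list of $2^{\widetilde O(n)}$ graphs fixed in advance. We apply (4) twice, each time to a set specified by the graph and by $\widetilde O(n^{1.01})$ further bits. We let $\mathcal F$ consist of all sets of these two forms.

The method follows the minimizers of the functions
$$F_k(y):=\ell_k(y)-\sum_{e\in Q}\ln s_e(y),\qquad \ell_0(y):=\sum_{e\in Q}\frac{s_e(y)}{s_e(0)},\qquad \ell_k:=\ell_0+\frac kT(\ell-\ell_0),$$
for $k=0,\dots,T$. Let $F_k^*$ be the infimum of $F_k$ over feasible points. The point $0$ minimizes $F_0$.

The constraints outside $Q$ have to be kept without reading them at every step. For this purpose each row edge has a *level* $h_e$, a moderate power of two that estimates its slack. To *refresh* $e$ at $y$ means to store it with the level satisfying $h_e\le s_e(y)<2h_e$. The next lemma shows that a few stored edges control all the others.

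**Lemma 1.** *After $\widetilde O(n^{1.52})$ operations of initialization, row edges with levels can be stored with $O(1)$ amortized operations per insertion or deletion, so that the following holds. Given an integer $H\ge0$, one can list a set of stored edges, the skeleton, whose size and listing time are $O(2^{-H}m)+\widetilde O(n^{1.52})$. It can be maintained during subsequent deletions, each of which adds $O(1)$ edges to it. At every moment:*

*(a) every level of a stored edge occurs in the skeleton;*

*(b) if $|s_e(y)-s_e(y')|\le\eta h_e$ on the skeleton, then $|s_e(y)-s_e(y')|\le(2H+1)\eta h_e$ for all stored edges.*

*Proof.* Split the groups into $O(\sqrt n)$ *bands* of at most $\lceil\sqrt n\rceil$ groups. For each row, band and level, keep the corresponding edges in a resizable array $e_1,e_2,\dots$. There are $\widetilde O(n^{1.5})$ arrays.

For $q\ge2$, call $(e_{\lfloor q/2\rfloor},e_q)$ a *link*. The *key* of a link $(e,e')$ is $(h_e,\sigma(e),\sigma(e'))$. Both hubs lie in one band, so there are $\widetilde O(n^{1.52})$ keys. For each key, keep its links in a doubly linked list, and call the first one its *witness*. An insertion appends an edge to an array. A deletion moves the last edge of the array into the vacated position. Either operation changes $O(1)$ positions, links and witnesses.

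The skeleton contains both edges of every witness. In an array that had length $\lambda$ when the skeleton was requested, it also contains the edges at positions $q\le\max\{1,2^{-H}\lambda\}$. This gives the size bounds and (a).

For (b), put $\Delta_e:=s_e(y)-s_e(y')$. The two edges of a link share their row, so $\Delta_{e'}-\Delta_e$ depends only on the key. Evaluating it on the witness gives $|\Delta_{e'}-\Delta_e|\le2\eta h_e$. Every stored edge is at most $H$ links away from a skeleton edge of its array. □

---

**Algorithm 1** Sampled Barrier Method

**Input:** Hub graph, objective $\ell$, sample $Q$.

1. Set $y^0=0$ and refresh all row edges at $y^0$. Put $\eta_p=\frac1{32(p+1)^3}$ for $p\ge0$.
2. **For** $k=1,\dots,T$:
   - Compute $(y^k,\mathcal A)$ by Algorithm 2 from $x=y^{k-1}$ and $F_k$.
   - **For** $p=\log T,\dots,0$ such that $2^{-p}T$ divides $k$, run the following *test of scale $p$*. Put $k'=k-2^{-p}T$ and request the skeleton with $H=2p$. While some skeleton edge has $|s_e(y^k)-s_e(y^{k'})|>\eta_ph_e$, delete it. Then refresh the deleted edges at $y^k$.

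**Output:** $y=y^T$ and the last set $\mathcal A$.

---

**Theorem 1.** *Algorithm 1 outputs a feasible point $y$ and a set of edges $\mathcal A\supseteq Q$ such that*
$$\frac12\sum_{e\in Q}\frac{s_e(z)}{s_e(y)}\le\ell(z)-\ell(y)+3N\qquad\text{whenever }s_e(z)\ge0\text{ for all }e\in\mathcal A.\tag{5}$$
*If $Q$ is good and*
$$\ell(0)-\ell(y)+\ell_0(y)=O(N),\tag{6}$$
*then the algorithm makes $O(m)$ operations and $|\mathcal A|=\widetilde O(n^{1.9})$.*

### 2.2. One Step of the Method

We use the following result, stated for the range of parameters that we need.

**Fact 1** (van den Brand et al., 2024, Definition 5.2 and Theorem 5.4). *There is a deterministic data structure with quality $\alpha=n^{o(1)}$ for a graph of size $n^{O(1)}$ with moderate capacities $u_e$, a vector $g\in\mathbb R^V$ with $\langle g,\mathbf 1\rangle=0$, a vector $y\in\mathbb R^V$ and a threshold $\delta=n^{-o(1)}$. One can insert or delete an edge, add a multiple of $\mathbf 1_v-\mathbf 1_w$ to $g$, and read a coordinate of $y$.*

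*The structure maintains an implicit set $\Omega\subseteq V$. It reports $\langle g,\mathbf 1_\Omega\rangle$ and an upper bound $\bar u$ on the capacity of the cut defined by $\Omega$, such that*
$$\frac{\langle g,\mathbf 1_\Omega\rangle}{\bar u}\le\frac1\alpha\min_{\Delta}\frac{\langle g,\Delta\rangle}{\sum_{e=(v,w)}u_e|\Delta_v-\Delta_w|}.$$
*A toggle of length $0<\eta\le1/\bar u$ adds $\eta\mathbf 1_\Omega$ to $y$. It returns a set containing every edge for which $u_e(y_v-y_w)$ has changed by at least $\delta$ since the edge was inserted or last returned.*

*Initialization costs $n^{o(1)}$ per edge and vertex, each operation has amortized cost $n^{o(1)}$, and $L$ toggles return $n^{o(1)}L$ edges in total.*

For $k\ge1$ we have $\ell_k=\sum_e\xi_{e,k}s_e$ with moderate coefficients. Fix a moderate $P$ such that, for all $e$ and all $k\ge1$,
$$\frac1P\le s_e(0)\le P,\qquad P\ge2\Lambda\sum_{e'}\xi_{e',k},\qquad P\ge\frac{\ell_k(0)+3N}{\xi_{e,k}}.$$
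In this subsection, $H:=\lceil\log n\rceil$, $\tau:=1/(60H)$ and $\delta:=\tau^2/(4\alpha)$.

A step starts at a point $x$. Put $\rho_e(y):=s_e(y)/s_e(x)-1$ and $\psi(s):=\frac1{Ps}-\ln s$. The step maintains a growing set $\mathcal A$ of *active* edges and a shrinking set $Q'\subseteq Q$, and descends on
$$M(y):=\Lambda F_k(y)+\sum_{e\in\mathcal A}\psi(s_e(y))+\Lambda\tau\sum_{e\in Q'}\rho_e(y)^2.$$
When a sampled slack moves noticeably, its quadratic term is dropped. The resulting decrease of $M$ pays for activating the unsampled edges that move with it.

Write $M(y)=\Lambda\ell_k(y)+\sum_{e\in\mathcal A}\varphi_e(s_e(y))$. Define $u_e(s):=|\psi'(s)|+\sqrt\Lambda/s$ for $e\in Q$, and $u_e(s):=|\psi'(s)|$ otherwise. Each active edge has a recorded slack $\bar s_e$. We run the structure of Fact 1 on $(V,\mathcal A)$ with capacities $u_e(\bar s_e)$ and
$$g=\Lambda\nabla\ell_k+\sum_{e\in\mathcal A}\varphi_e'(\bar s_e)\nabla s_e.$$

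---

**Algorithm 2** One Step

**Input:** Point $x$, function $F_k$.

1. Set $y=x$ and $Q'=Q$. Let $\mathcal A$ consist of $Q$, the hub edges and the skeleton with parameter $H$. Set $\bar s_e=s_e(x)$ on $\mathcal A$.
2. **While** $g\ne0$ and $\langle g,\mathbf 1_\Omega\rangle\le-\bar u/(8\alpha)$, make a toggle whose length is the power of two in $(\delta/(2\bar u),\delta/\bar u]$. Before the next toggle, process every returned edge and every edge that becomes active as follows.
   - If $|\rho_e(y)|\ge\tau^2$, remove $e$ from $Q'$.
   - If $|\rho_e(y)|\ge\tau$ and $e$ is stored, delete it from the storage of Lemma 1 and add the new skeleton edges to $\mathcal A$. The edge $e$ stays active.
   - Set $\bar s_e=s_e(y)$, insert $e$ anew in the structure of Fact 1, and update $g$.
3. Put the deleted edges back into the storage with their old levels.

**Output:** $y,\mathcal A$.

---

**Lemma 2.** *Suppose that all slacks at $x$ lie in $[1/(20P),P]$ and that all row edges are stored with*
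$$h_e/2\le s_e(x)\le5h_e/2.\tag{7}$$
*Then Algorithm 2 terminates, all slacks at $y$ lie in $[1/(20P),P]$, and (5) holds with $\ell_k$ in place of $\ell$. If $Q$ is good and $\Gamma:=F_k(x)-F_k^*$, then*
$$F_k(y)-F_k^*\le\Gamma/4+n,\qquad|\mathcal A|=\widetilde O(n^{1.52}+W\Gamma),$$
*and the number of operations is $n^{o(1)}(n^{1.52}+\Lambda\Gamma)$.*

*Proof.* **Feasibility.** Before a toggle, every active edge satisfies $u_e(\bar s_e)|s_e(y)-\bar s_e|\le\delta$. The toggle changes this quantity by at most $\delta$, because an edge of the cut has capacity at most $\bar u$. Thus, at all times,
$$|s_e(y)/\bar s_e-1|\le2\delta\ \text{ on }\mathcal A,\qquad |s_e(y)/\bar s_e-1|\le2\delta/\sqrt\Lambda\ \text{ on }Q.\tag{8}$$
It follows that active slacks stay positive, that $|\rho_e|\le2\tau^2$ on $Q'$, and that $|\rho_e|\le2\tau$ on the skeleton throughout each toggle. By (7) and Lemma 1(b), every stored edge has
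$$|\rho_e(y)|\le10(2H+1)\tau\le1/2.$$
Every inactive edge is stored, so $y$ stays feasible. Moreover, each edge enters $\mathcal A$ with $\psi(s_e(y))=O(\log n)$.

**Descent.** Applying (8) to each of the at most three terms of $\varphi_e$, we get
$$|\varphi_e'(s_e(y))-\varphi_e'(\bar s_e)|=O(\delta)\,u_e(\bar s_e)\le\frac{u_e(\bar s_e)}{32\alpha}.\tag{9}$$
So the derivative of $M$ along a toggle is at most $-\bar u/(16\alpha)$, and each toggle lowers $M$ by at least $\delta/(32\alpha)$. Each removal from $Q'$ lowers $M$ by at least $\Lambda\tau^5$.

Only activations can raise $M$, so $M\le n^{O(1)}$ throughout. The terms $\Lambda\xi_{e,k}s_e$ and $1/(Ps_e)$ then force all active slacks to be moderate. In particular, the capacities are moderate and $\psi(s_e)\ge-O(\log n)$. Since $F_k(y)\ge F_k^*$, after $L$ toggles we have
$$\frac{\delta L}{32\alpha}+\Lambda\tau^5|Q\setminus Q'|+\Lambda\tau\sum_{e\in Q'}\rho_e(y)^2\le\Lambda\Gamma+O(|\mathcal A|\log n).\tag{10}$$
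This proves termination.

The graph $(V,\mathcal A)$ is connected, by Lemma 1(b) with $\eta=0$. Hence toggle lengths are moderate powers of two, and the coordinates of $y$ have $O(\log n)$ bits. For the same reason, the capacities and $g$ can be rounded to $O(\log n)$ bits, keeping $\langle g,\mathbf 1\rangle=0$, with an effect smaller than the error allowed in (9). Our constants leave room for this.

**Optimality.** From now on, $y,\mathcal A,Q'$ denote the final values. By the stopping rule, the minimum in Fact 1 is at least $-1/8$. Together with (8) and (9), this gives, for every $z\in\mathbb R^V$,
$$\langle\nabla M(y),z-y\rangle\ge-\frac14\sum_{e\in\mathcal A}u_e(s_e(y))\,|s_e(z)-s_e(y)|.$$
Put $\theta_e:=s_e(z)/s_e(y)-1$ and $\nu_e:=1+1/(Ps_e(y))$. Let $\omega_e:=\frac1{4\sqrt\Lambda}+3\tau|\rho_e(y)|$ on $Q'$ and $\omega_e:=\frac1{4\sqrt\Lambda}$ on $Q\setminus Q'$, so that $\omega_e\le1/2$. Expanding $\nabla M$, we obtain
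$$\ell_k(z)-\ell_k(y)\ge\sum_{e\in Q}(\theta_e-\omega_e|\theta_e|)+\frac1\Lambda\sum_{e\in\mathcal A}\nu_e\left(\theta_e-\frac{|\theta_e|}4\right).\tag{11}$$

First let $z-y$ be $-1$ on rows, $0$ on hubs and $1$ on columns. Every slack grows by one, so all terms on the right of (11) are positive, and $\sum_{e'}\xi_{e',k}\ge3/(4\Lambda s_e(y))$ for each active $e$. Therefore $s_e(y)\ge1/P$ and $\nu_e\le2$ on $\mathcal A$. An inactive edge $e$ shares its level with a skeleton edge $e'$, so
$$s_e(y)\ge h_e/4\ge s_{e'}(y)/15\ge1/(20P).$$

Next let $s_e(z)\ge0$ on $\mathcal A$, so that $\theta_e\ge-1$ there. The last term of (11) is at least $-3|\mathcal A|/\Lambda\ge-N$, because $|\mathcal A|\le2m\le4WN$. Also $\theta-|\theta|/2\ge(1+\theta)/2-3/2$ for $\theta\ge-1$. This proves (5) for $\ell_k$. Taking $z=0$ gives $\ell_k(y)\le\ell_k(0)+3N$, so all slacks at $y$ are at most $P$.

Finally, for $w\in[1/2,3/2]$ and $\theta>-1$ we have $w\theta-\ln(1+\theta)\ge1-w+\ln w\ge-(w-1)^2$. Applying (11) to feasible points $z$ yields
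$$F_k(y)-F_k^*\le\sum_{e\in Q}\omega_e^2+\frac{3|\mathcal A|}\Lambda\le18\tau^2\sum_{e\in Q'}\rho_e(y)^2+\frac{4|\mathcal A|}\Lambda.\tag{12}$$

**Size of the active set.** Assume that $Q$ is good. Divide the row edges into $O(\log n)$ classes according to $\lfloor\log s_e(x)\rfloor$. In each class, choose $O(|V|)$ edges of $Q'$ such that the ends of every edge of $Q'$ in the class are joined by an undirected path of at most $4H$ chosen edges. The greedy spanner provides such a choice (Althöfer et al., 1993).

Let $U$ be the set of row edges whose ends are not joined by such a path of chosen edges of their own class. It is specified by $x$ and the chosen edges, so $U\in\mathcal F$. By construction, $U\cap Q\subseteq Q\setminus Q'$.

The edges of $Q'$ had $|\rho|\le2\tau^2$ during the whole step. Summing along a path, we see that a row edge outside $U$ always had $|\rho_e|\le4H\cdot2\tau^2\cdot2<\tau$, so it was never deleted. Hence there were at most $|U|$ deletions. By Lemma 1, (4) and (10),
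$$|\mathcal A|\le\widetilde O(n^{1.52})+O(W|Q\setminus Q'|)\le\widetilde O\left(n^{1.52}+W\Gamma+\frac W\Lambda|\mathcal A|\right).$$
As $W/\Lambda=O(n^{-0.05})$, the last term is absorbed by the left side. This proves the bound on $|\mathcal A|$. Now (10) and (12) give
$$F_k(y)-F_k^*\le18\tau\Gamma+\widetilde O(|\mathcal A|/\Lambda)\le\Gamma/4+n.$$
The number of operations is $n^{o(1)}(n^{1.52}+|\mathcal A|+L)$, and (10) bounds $L$ as required. □

### 2.3. Complexity of the Method

*Proof of Theorem 1.* We first check that (7) holds for $x=y^k$ after the tests at time $k$. Suppose that $e$ was last refreshed at time $k_0$. The interval $[k_0,k]$ splits into dyadic intervals, at most two of each length, and $e$ survived the test of each of them. By Lemma 1(b),
$$|s_e(y^k)-s_e(y^{k_0})|\le2\sum_{p\ge0}(4p+1)\eta_ph_e\le\frac{\pi^2}{24}h_e<\frac{h_e}2.$$
This gives (7). Thus Lemma 2 applies at every step, and its last application proves (5).

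**Cost of the steps.** Assume that $Q$ is good and (6) holds. Put $\Gamma_k:=F_k(y^{k-1})-F_k^*$ and $\gamma_k:=F_k(y^k)-F_k^*$, so that $\gamma_0=0$. Since $F_k=F_{k-1}+(\ell-\ell_0)/T$,
$$\Gamma_k-\gamma_k=F_k(y^{k-1})-F_k(y^k)\le\gamma_{k-1}+\frac{(\ell-\ell_0)(y^{k-1})-(\ell-\ell_0)(y^k)}T.$$
We sum over $k$ and use (6) and $\gamma_k\le\Gamma_k/4+n$. This gives $\sum_k\Gamma_k\le\frac12\sum_k\Gamma_k+2nT+O(N/T)$. As $nT=o(N/T)$, we conclude that
$$\sum_{k=1}^T(\Gamma_k+\gamma_k)=O(N/T).\tag{13}$$
By Lemma 2, all steps together cost $n^{o(1)}(Tn^{1.52}+\Lambda N/T)\le n^{1.95+o(1)}=o(m)$, and $|\mathcal A|=\widetilde O(n^{1.9})$.

**Cost of the tests.** Define the pseudometric $d_e(y,y'):=\min\{1,|\ln(s_e(y)/s_e(y'))|\}$. The midpoint of $y^{k-1}$ and $y^k$ is feasible. Comparing $F_k$ at these three points, we get
$$\frac{\Gamma_k+\gamma_k}2\ge\sum_{e\in Q}\ln\cosh\left(\frac12\ln\frac{s_e(y^k)}{s_e(y^{k-1})}\right)\ge\frac1{10}\sum_{e\in Q}d_e(y^{k-1},y^k)^2.$$
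The tests of scale $p$ concern $2^p$ non-overlapping intervals $[k',k]$ of length $2^{-p}T$. The triangle inequality, the Cauchy–Schwarz inequality and (13) imply
$$\sum_{[k',k]\text{ of scale }p}\ \sum_{e\in Q}d_e(y^{k'},y^k)^2=O(2^{-p}N).\tag{14}$$

During a test, every row edge satisfies $\min\{s_e(y^{k'}),s_e(y^k)\}\le3h_e$. For $p=\log T$ this follows from (7) at time $k'=k-1$. In the later tests at time $k$, the edge has either survived that first test or been refreshed, so $s_e(y^k)\le3h_e$. Consequently, every deleted edge lies in
$$U:=\{e\in E:d_e(y^{k'},y^k)\ge\eta_p/4\}.$$
This set is specified by two points and $p$, so $U\in\mathcal F$. By Lemma 1, (4) and (14), the tests of scale $p$ cost
$$2^p\left(O(4^{-p}m)+\widetilde O(n^{1.52})\right)+O(W\eta_p^{-2}2^{-p}N)=O\left((p+1)^62^{-p}m\right)+\widetilde O(2^pn^{1.52}).$$
The sum over $0\le p\le\log T$ is $O(m)$, and so is the cost of initialization. □

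## 3. Complexity of OT Distance by the Sampled Barrier Method

We divide $C$ and $\varepsilon$ by a power of two so that $1/2<\|C\|_\infty\le1$. For a vector $\pi$ indexed by rows and columns, put
$$S_{ij}(\pi):=C_{ij}-\pi_i+\pi_j,\qquad S_e(\pi):=\min_{j\in G}S_{ij}(\pi)\quad\text{for }e=(i,G).$$
The constraints of the problem dual to (1) are $S_{ij}(\pi)\ge0$.

### 3.1. Compression of the Cost Matrix

To make constant-factor progress, it is enough to know each $S_{ij}$ up to a constant factor. We say that a hub graph *fits* $\pi$ if, for every $e=(i,G)$, every $j\in G$ and the hub edge $e'=(\sigma(e),j)$,
$$\tfrac14S_{ij}(\pi)\le s_e(0)+s_{e'}(0)\le\tfrac12S_{ij}(\pi),\qquad s_e(0)\ge\tfrac18S_e(\pi).\tag{15}$$

**Lemma 3.** *Let $C$ have at most $d\ge2$ distinct entries. There is a partition into groups with*
$$m=O\left(\frac{n^2\log\min\{d,\log n\}}{\log n}\right)$$
*and the following property. Suppose that $K=O(\log n)$ vectors $\pi^0,\pi^1,\dots$ with $O(\log n)$-bit coordinates arrive one at a time, with $S_{ij}(\pi^0)\ge1$ and $S_{ij}(\pi^{k+1})\ge S_{ij}(\pi^k)/2$. Then hub graphs that fit them can be built deterministically, as they arrive, in $O(n^2+Km)$ operations in total.*

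*Proof.* We count and number the distinct entries of $C$ by radix sort in $O(n^2)$ operations.

**Case $d\le\log n$.** Use groups of $\lfloor0.01\log n/\lceil\log d\rceil\rfloor$ consecutive columns; the last group may be smaller. Give $G$ one hub for each vector $(C_{ij})_{j\in G}$ that occurs, and set
$$s_e(0)=\tfrac12S_e(\pi^k)-2^{-k-2},\qquad s_{e'}(0)=\tfrac12\left(S_{ij}(\pi^k)-S_e(\pi^k)\right)+2^{-k-2}.$$
The second expression depends on $i$ only through the hub. Since $S_e(\pi^k)\ge2^{-k}$, (15) holds. Once $\min_{j\in G}(C_{ij}+\pi^k_j)$ is known for each hub, a row edge takes $O(1)$ operations.

**Case $d>\log n$.** We keep the matrix $S$ at several precisions. Put $\epsilon_p:=2^{-4\cdot2^p}$. Let *format $p$* be a floating-point format with relative rounding error at most $\epsilon_p/4$. All numbers involved are zero or have moderate absolute value, so this format needs $w_p=\Theta(2^p+\log\log n)$ bits. Let $J$ be the largest $p$ with $w_p\le0.01\log n$. Then $2^J=\Theta(\log n)$.

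For $0\le p\le J$, we keep a matrix $A_p$ in format $p$. It approximates $S(\pi^k)$ with entrywise relative error at most $\epsilon_p$, where $k$ is the latest multiple of $2^p$. At time $k$ we recompute the matrices with $2^p\mid k$, in decreasing order of $p$. The matrix $A_J$ is computed directly from $C$.

For $p<J$, the matrix $A_{p+1}$ refers to a time $k'\in\{k,k-2^p\}$. We round $\Delta:=S(\pi^k)-S(\pi^{k'})$ to format $p+1$, add it to $A_{p+1}$, and round the sum to format $p$. Entrywise, both $S(\pi^{k'})$ and $|\Delta|$ are at most $2^{2^p}S(\pi^k)$. So the relative error is at most $2\cdot2^{2^p}\epsilon_{p+1}\le\epsilon_p/4$ before the last rounding, and at most $\epsilon_p$ after it.

To do this quickly, store each row as a bit string and cut it into chunks of $\lfloor0.01\log n/w_{p+1}\rfloor$ entries. A table with $O(n^{0.02})$ entries adds two chunks and rounds the result in one lookup.

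It remains to produce the chunks of the rounded $\Delta$. We have $\Delta_{ij}=\beta_j-\beta_i$ with $\beta=\pi^k-\pi^{k'}$. After sorting the rows by $\beta_i$, each rounded column is monotone and takes at most $n^{0.01}$ values. Hence, for a fixed range of columns, the chunk changes only $\widetilde O(n^{0.01})$ times as we go through the rows. We find these changes by binary search and copy the chunk in between.

One recomputation of $A_p$ thus costs $O(n^2(2^p+\log\log n)/\log n)$, and this also holds for $p=J$. The total is
$$\sum_{p=0}^J(1+K2^{-p})\,O\left(\frac{n^2(2^p+\log\log n)}{\log n}\right)=O\left(n^2+\frac{Kn^2\log\log n}{\log n}\right).$$

Finally, use groups of $\lfloor0.01\log n/w_0\rfloor$ consecutive columns, with one hub for each bit string $((A_0)_{ij})_{j\in G}$ that occurs. Since $\epsilon_0=1/16$, the number $v_j:=\frac38(A_0)_{ij}$ lies between $\frac14S_{ij}(\pi^k)$ and $\frac12S_{ij}(\pi^k)$. Setting $s_e(0)=\frac12\min_{j\in G}v_j$ and $s_{e'}(0)=v_j-s_e(0)$ gives (15). □

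### 3.2. Algorithm and Its Complexity

Algorithm 3 alternates between compression and Algorithm 1, and collects a small set $Y$ of entries of $C$. The *entries* of a row edge $(i,G)$ are the pairs $(i,j)$ with $j\in G$.

The *restricted problem* on $Y$ is the minimum-cost flow problem from the rows to the columns with the following arcs. Each $(i,j)\in Y$ is an arc of cost $C_{ij}$. An extra vertex $o$ has arcs $i\to o$ of cost $1$ and $o\to j$ of cost $0$. We solve this problem by the following result.

**Fact 2** (van den Brand et al., 2023). *A minimum-cost flow problem with $m'$ arcs and polynomially bounded integer data can be solved exactly, with an integral flow, by a deterministic algorithm in $(m')^{1+o(1)}$ operations.*

Let $\deg(i)$ and $\deg(G)$ be the numbers of pairs in $Q$ that contain $i$ and $G$, respectively.

---

**Algorithm 3** Approximate OT by the Sampled Barrier Method

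**Input:** Accuracy $\varepsilon$.

1. Set $\varepsilon'=\varepsilon/4$, $\tilde r=(1-\varepsilon')r+\varepsilon'\mathbf 1/n$ and $\tilde c=(1-\varepsilon')c+\varepsilon'\mathbf 1/n$. Write $\langle b,z\rangle=\sum_i\tilde r_iz_i-\sum_j\tilde c_jz_j$ and $\tilde c(G)=\sum_{j\in G}\tilde c_j$.
2. Set $t_k=(9/8)^k$, and let $K$ be the least integer with $256/t_K\le\varepsilon'$.
3. Take the groups of Lemma 3 and draw $Q$. Let $Y_0$ be the set of entries of the elements of $Q$. Set
$$\pi^0_i=-1-\left\lceil\frac{\deg(i)}{N\tilde r_i}\right\rceil,\qquad\pi^0_j=\left\lceil\frac{\deg(G)}{N\tilde c(G)}\right\rceil\quad(j\in G).$$
4. **For** $k=0,\dots,K-1$:
   - Build a hub graph that fits $\pi^k$ by Lemma 3.
   - Compute $(y,\mathcal A)$ by Algorithm 1 with $\ell(y)=-\frac18Nt_{k+1}\langle b,y\rangle+\frac1{256}\ell_0(y)$.
   - Set $\pi^{k+1}=\pi^k+y$ on rows and columns. Obtain $Y_{k+1}$ from $Y_k$ by adding the entries of the row edges in $\mathcal A$.
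5. Solve the restricted problem on $Y_K$ with marginals $r,c$. Form $\widehat X$ by greedily pairing the flow into $o$ with the flow out of $o$.

**Output:** $\widehat X$.

---

**Theorem 2.** *Let $C$ have at most $d\ge2$ distinct entries, and let $0<\varepsilon\le\|C\|_\infty/2$. Algorithm 3, restarted whenever it exceeds a suitable constant multiple of the bound below, always outputs $\widehat X\in\mathcal U(r,c)$ satisfying (2). Its expected number of operations is*
$$O\left(n^2+n^2\,\frac{\log(\|C\|_\infty/\varepsilon)}{\log n}\,\log\min\{d,\log n\}\right).$$
*For $\varepsilon=1/(2D)$, in the original integer units of $C$, the plan is optimal. Any smaller $\varepsilon$ is replaced by this value.*

For comparison, at $\varepsilon=\|C\|_\infty n^{-1/\log\log n}$ the first-order bounds in Table 1 exceed $n^2$ by more than any power of $\log n$, and the bound of (van den Brand et al., 2020) exceeds it by a polylogarithmic factor. Theorem 2 gives $O(n^2)$.

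The proof rests on one invariant. Define the convex set
$$\mathcal Z_k:=\{z:\ S_{ij}(z)\ge0\text{ for }(i,j)\in Y_k,\quad z_i-z_j\le1\text{ for all }i,j\}.$$
It is the dual feasible set of the restricted problem on $Y_k$. It contains every $z$ with $S(z)\ge0$, and $\mathcal Z_{k+1}\subseteq\mathcal Z_k$.

**Lemma 4.** *In Algorithm 3, the assumptions of Lemma 3 and Section 2.1 hold, and every call of Algorithm 1 satisfies (6). For all $k\le K$, we have $S(\pi^k)>0$ and*
$$0\le R_k(z):=\frac1N\sum_{e\in Q}\frac{S_e(z)}{S_e(\pi^k)}\le t_k\langle b,\pi^k-z\rangle+256\qquad\text{for all }z\in\mathcal Z_k.\tag{16}$$

*Proof.* The lower bound in (16) holds because $Y_0\subseteq Y_k$. We prove the rest by induction on $k$, together with
$$S_{ij}(\pi^k)\ge2^{-k},\qquad\langle b,\pi^k\rangle\ge-5-32\sum_{l=1}^kt_l^{-1}.\tag{17}$$

**Initial point.** For $k=0$, (17) follows from the definition of $\pi^0$. For $z\in\mathcal Z_0$, put $\beta_i:=\max_{i'}z_{i'}-z_i$ and $\beta_j:=1+z_j-\max_{i'}z_{i'}$. These numbers are nonnegative, and $S_{ij}(z)\le\beta_i+\beta_j$. Bounding the minimum over $G$ by the $\tilde c$-weighted mean, we get, for $e=(i,G)\in Q$,
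$$\frac{S_e(z)}{NS_e(\pi^0)}\le\frac{\tilde r_i\beta_i}{\deg(i)}+\frac{\sum_{j\in G}\tilde c_j\beta_j}{\deg(G)}.$$
Therefore $R_0(z)\le\sum_i\tilde r_i\beta_i+\sum_j\tilde c_j\beta_j=1-\langle b,z\rangle\le\langle b,\pi^0-z\rangle+6$.

**Validity of the call.** Suppose that (16) and (17) hold for $k$. Then
$$\sum_{i,j}\tilde r_i\tilde c_jS_{ij}(\pi^k)\le1-\langle b,\pi^k\rangle=O(1).$$
Since $K=O(\log n)$, all $S_{ij}(\pi^k)$ are moderate, uniformly in $k$, and so are the $s_e(0)$.

Next, $-\langle b,y\rangle=\sum_{i,j}\tilde r_i\tilde c_j(y_j-y_i)$. Up to a constant, $y_j-y_i$ is the sum of the two slacks on the path from $i$ to $j$, and every edge lies on such a path. Hence $\ell$ has the required form up to an additive constant, which plays no role. The graph is determined by the input and by $\pi^0,\dots,\pi^k$, that is, by $\widetilde O(n)$ further bits. Thus Theorem 1 applies.

As $y$ is feasible, (15) gives
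$$S_{ij}(\pi^{k+1})\ge\tfrac12S_{ij}(\pi^k)+s_e(y)\qquad\text{for }e=(i,G),\ j\in G.\tag{18}$$
Taking $z=0$ in (5) gives $\ell(y)\le\ell(0)+3N\le4N$, whence $t_{k+1}\langle b,y\rangle\ge-32$. These two inequalities prove (17) for $k+1$ and the condition of Lemma 3.

Taking $z=\pi^{k+1}$ in (16) gives $t_k\langle b,y\rangle\le256$. So $\ell(y)\ge-O(N)$ and $\ell_0(y)=256\,\ell(y)+32Nt_{k+1}\langle b,y\rangle=O(N)$. This proves (6).

**The invariant.** Let $z\in\mathcal Z_{k+1}$. Put $\zeta:=\langle b,\pi^k-z\rangle$ and $\bar z:=(z+\pi^k)/2\in\mathcal Z_k$. Define $z':=(z-\pi^k)/4$ on rows and columns, and $z'_\sigma:=\min_{j\in G}(s_{(\sigma,j)}(0)+z'_j)$ on each hub $\sigma$ of a group $G$. All hub edges have nonnegative slack at $z'$. For a row edge $e=(i,G)$,
$$s_e(z')=\min_{j\in G}\left(s_e(0)+s_{(\sigma(e),j)}(0)+\tfrac14S_{ij}(z)-\tfrac14S_{ij}(\pi^k)\right),$$
so (15) implies
$$\tfrac14S_e(z)\le s_e(z')\le\tfrac12S_e(\bar z).$$
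In particular, $s_e(z')\ge0$ on $\mathcal A$, and (5) applies to $z'$.

By (18), $s_e(y)\le S_e(\pi^{k+1})$, so the left side of (5) is at least $NR_{k+1}(z)/8$. By (15) and (16),
$$\ell_0(z')\le4NR_k(\bar z)\le N(2t_k\zeta+1024).$$
Multiplying (5) by $8/N$ and using $\ell_0(y)\ge0$, we obtain
$$R_{k+1}(z)\le t_{k+1}\left(\langle b,y\rangle+\frac\zeta4\right)+\frac{t_k\zeta}{16}+56=t_{k+1}\langle b,\pi^{k+1}-z\rangle-\frac{25}{32}t_k\zeta+56.$$
By (16) for $k$, $-t_k\zeta\le256$. So the last two terms sum to at most $256$. □

*Proof of Theorem 2.* Let $\mathrm{OT}_Y$ denote the value of the restricted problem on $Y_K$. By linear programming duality, (16) and $S(\pi^K)>0$,
$$\mathrm{OT}_Y(\tilde r,\tilde c)=\max_{z\in\mathcal Z_K}\langle b,z\rangle\le\langle b,\pi^K\rangle+\frac{256}{t_K}\le\mathrm{OT}(\tilde r,\tilde c)+\varepsilon'.$$
Mixing an optimal plan with the uniform plan shows that $\mathrm{OT}(\tilde r,\tilde c)\le\mathrm{OT}(r,c)+\varepsilon'$.

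From a flow with marginals $\tilde r,\tilde c$, we can remove mass at most $2\varepsilon'$ so that its marginals do not exceed $r,c$, and then send the missing mass through $o$. Hence
$$\mathrm{OT}_Y(r,c)\le\mathrm{OT}_Y(\tilde r,\tilde c)+2\varepsilon'\le\mathrm{OT}(r,c)+\varepsilon.$$
Pairing the flow at $o$ does not raise the cost, because $\|C\|_\infty\le1$. This proves (2), whether or not $Q$ is good.

In the original units, both $\langle C,\widehat X\rangle$ and $\mathrm{OT}(r,c)$ are multiples of $1/D$. They therefore coincide for $\varepsilon=1/(2D)$.

Now let $Q$ be good. By Lemmas 3 and 4 and Theorem 1, steps 1–4 cost $O(n^2+Km)$, where $K=O(\log(\|C\|_\infty/\varepsilon))$. Also $|Y_K|=\widetilde O(n^{1.9})$, so step 5 costs $O(n^2)$ by Fact 2. Substituting $m$ from Lemma 3 gives (3). Since $Q$ is good with probability $1-o(1)$, restarts change the expected cost by a constant factor. □

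**Corollary 1.** *Problem (1), and in particular the assignment problem with polynomially bounded integer costs, can be solved exactly in $O(n^2\log\log n)$ expected operations. If $C$ has $O(1)$ distinct entries, $O(n^2)$ expected operations suffice. A maximum matching in a bipartite graph with $n$ vertices on each side can be found in $O(n^2)$ expected operations.*

*Proof.* Apply Theorem 2 with $\varepsilon=1/(2D)$. For uniform marginals and $D=n$, the matrix $n\widehat X$ is a permutation matrix. For matching, give cost $0$ to edges and cost $1$ to non-edges. □

Packing several matrix entries into a word is used only in Lemma 3. With groups of one column, one hub per column and the slacks from the first case of that lemma, the same proof gives $O(n^2\log(\|C\|_\infty/\varepsilon))$ operations for arbitrary costs without any packing.

### 3.3. Lower Bound

For completeness, we include the standard argument showing that $O(n^2)$ cannot be improved.

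**Proposition 1.** *An algorithm that always outputs a plan satisfying (2) with $\varepsilon=1/2$ reads $\Omega(n^2)$ entries in expectation on some instance with $C\in\{0,1\}^{n\times n}$ and uniform marginals.*

*Proof.* Put one zero in each row, at independent uniform positions, and ones elsewhere. The optimal value is the fraction of columns without a zero, whose expectation is at most $1/e$.

Suppose that the algorithm reads $\theta n^2$ entries on average. On average, at most $2\theta n$ rows receive more than $n/2$ reads. Each of the first $n/2$ reads in a row finds its zero with probability at most $2/n$, which accounts for at most $2\theta n$ further rows. In every other row, the zero is uniformly distributed over at least $n/2$ unread positions. So the expected cost of the output is at least $1-4\theta-2/n$. It is also at most $1/e+1/2$, which forces $\theta\ge0.03$ for large $n$. □

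## 4. Conclusion

We have shown that finding an approximate OT plan has expected complexity $\Theta(n^2)$ for every relative accuracy between $n^{-1/\log\log n}$ and $1/2$. An exact plan for polynomially bounded integer data costs $O(n^2\log\log n)$ operations in general, and $\Theta(n^2)$ when the cost takes a bounded number of values. The result is theoretical: Facts 1 and 2 contribute lower-order terms only for very large $n$, and we make no claim about practical speed.

Two questions remain open. The first is whether $O(n^2)$ operations suffice for an exact solution with general costs. Our factor $\log\log n$ arises only in Lemma 3, from the exponents of the slacks and from the number of precisions kept. The second is whether the sample $Q$, which is the only source of randomness, can be chosen deterministically.
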